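\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Kst}{\mathcal{K}_{\mathrm{st}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lat}{\mathcal{L}}
\newcommand{\Pat}{\mathcal{P}}
\newcommand{\Loc}{\mathsf{L}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Gr}{\mathrm{Gr}}

\title{Freed-Moore $K$-theory with average symmetry}
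\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
In a disordered crystal, the space group is a symmetry of the ensemble but not of the samples. We classify the free-fermion insulators with such an average symmetry, for independent disorder and in the mobility gap regime, in every dimension $d$ and for every twisting. The group of stable phases is the image of the restriction from the $d$-skeleton to the $(d-1)$-skeleton in a Freed-Moore $K$-theory of the classifying space of the average symmetry group. We also determine which clean phases survive disorder, and prove the existence of phases with no clean representative.
\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}
\label{sec:introduction}

\subsection{Average symmetry}

A band insulator with a symmetry group $G$ has a class in the twisted equivariant $K$-theory of Freed and Moore \cite{F-M}. The twisting data $(\phi, \tau, c)$ record which symmetries are anti-linear, how they compose, and which of them reverse the energy. One theory thus covers the ten classes of Kitaev's table \cite{Kit} together with their crystalline refinements. Gomi \cite{G} laid its foundation, and showed that it can be formulated by Karoubi's triples, that is, by pairs of flattened Hamiltonians.

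This classification assumes that each sample has the symmetry $G$. In a disordered crystal, most elements of $G$ preserve only the probability distribution of the samples. They are called \textit{average symmetries}. Moreover, the spectral gap is usually filled with localized states, leaving a \textit{mobility gap}. Physicists have found that the classification of the resulting \textit{statistical insulators} differs from the clean one in a subtle way:
\begin{itemize}
\item
Some phases protected by a symmetry remain non-trivial when the symmetry holds on average only \cite{RKS,FHEA}.

\item
Other distinctions are erased. This is worked out for mirrors, two-fold rotations and inversions in \cite{CMAB}, by means of boundary states.

\item
There appear to be \textit{intrinsic} phases, which cannot be deformed to any clean insulator. An axion insulator of this kind is proposed in \cite{CWBS}, on the basis of a real space construction and numerical simulation.
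\end{itemize}
For interacting ensembles, a classification by decorated domain walls is proposed in \cite{M-W,MZBCW,SZQB}. Its characteristic rule is that localization removes the zero-dimensional decorations. All these works rest on physical arguments. Zijderveld, Chaou, Araya Day and Akhmerov \cite{ZCAA} construct invariants in many cases, and ask whether a statistical phase can always be detected by an invariant.

On the mathematical side, strong invariants are known to exist in a mobility gap \cite{BES,P-S,St}, and to be complete in a suitable space of spectrally gapped systems \cite{C-S}. They do not see an average symmetry.

\subsection{The purposes of this paper}

We give a complete invariant of statistical insulators, and then compare it with the clean invariant.

\subsubsection{Classification}

Let $G$ act properly and cocompactly on $V = \R^d$ by isometries, and let $(\phi, \tau, c)$ be any twisting data. A finite normal subgroup $G_0 \subset G$ is the group of exact symmetries, and $\Gamma = G/G_0$ is the group of average symmetries. Thus $\Gamma$ may contain translations, point group elements, and internal symmetries such as time reversal. The disorder is a family of independent random variables indexed by $\Gamma$.

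A statistical insulator is a covariant random self-adjoint involution which is approximated, in mean square and faster than any power of $r$, by operators of range $r$ reading the disorder within distance $r$. The sign of an Anderson localized Hamiltonian is an example (Proposition \ref{prop:mobility_gap}). Karoubi's triples of such involutions form a group $\Kst$. Two insulators have the same class exactly when they are homotopic after a common insulator is added to both.

For a proper cocompact $\Gamma$-space $W$, let $\K^V(W)$ be the Karoubi $K$-group of the groupoid $W//G$, twisted by $(\phi, \tau, c)$ and by the Clifford algebra of $V$. This is a Freed-Moore $K$-group of degree $d$ (Remark \ref{rem:Freed_Moore}). Let $Y^k$ denote the $k$-skeleton of a contractible free $\Gamma$-CW complex having finitely many orbits of cells in each dimension.

\begin{thm} \label{thm:main}
There is an isomorphism of groups
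$$
\nu : \ \Kst \overset{\cong}{\longrightarrow}
\mathrm{Im}\big( \K^V(Y^d) \to \K^V(Y^{d-1}) \big).
$$
Every class in $\Kst$ is represented by a random Hamiltonian of finite range with a uniform spectral gap, paired with a clean atomic insulator.
\end{thm}

For free fermions with independent disorder, this answers the question in \cite{ZCAA}. It also proves the analogue of the rule in \cite{M-W,MZBCW}: The group $\Kst$ is built from subquotients of $H^p(\Gamma; T_{d-p})$ with $0 \le p \le d-1$, where $T_j$ is the group of $j$-dimensional strong phases with symmetry $G_0$ (Corollary \ref{cor:layers}).

\subsubsection{Comparison with clean phases}

The clean phases form the group $\K^V(V)$, and the passage to $\Kst$ is the pull-back under an equivariant map $Y^{d-1} \to V$ (Corollary \ref{cor:clean}). Its kernel and cokernel describe the phases which disorder erases and creates. For instance, in dimension three with no exact symmetry other than charge conservation, we get
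$$
\Kst \cong H^1(\Gamma; \Z_w), \qquad w = \phi \cdot c \cdot \det,
$$
for every magnetic space group and every $\tau$. If $w$ is non-trivial, this group has exactly one non-zero torsion element, the axion class. We prove that it is intrinsic in the symmetry settings considered in \cite{CWBS}, and also for an average time reversal of square $+1$ (Corollary \ref{cor:axion}).

\medskip

The number $d - 1$ has a combinatorial origin. A spectral localizer \cite{L-S} turns an insulator into a $K$-class on a complex whose points are the patterns of disorder seen through a window of radius $R$. This complex is $d$-dimensional, and we show that its spheres of dimension at most $d-1$ can be filled by using polynomially many patterns. Since the localizer fails with probability $O(R^{-\infty})$, a polynomial number of patterns can be sampled without meeting a failure. This defines $\nu$. To prove completeness, we deform an insulator, cluster by cluster, to one made of finitely many fixed samples pasted on a random tiling.

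Complexes of patterns come from tiling theory \cite{A-P}. The idea of measuring an ensemble on auxiliary configurations which are locally indistinguishable from it appears in \cite{ZCAA}, where the configurations are exactly symmetric. Classifying spaces of space groups appear for clean interacting phases in \cite{T-E}.

\subsection{Outline of the paper}

In \S\ref{sec:statistical}, we define $\Kst$. In \S\ref{sec:localizer}, we treat uniformly gapped families over a subshift, for which the localizer is an isomorphism. The invariant $\nu$ is constructed in \S\ref{sec:invariant}. The deformation to a uniformly gapped family is carried out in \S\ref{sec:defects}. In \S\ref{sec:classification}, we prove Theorem \ref{thm:main} and its corollaries. Appendix \ref{sec:bott} and Appendix \ref{sec:percolation} contain two postponed proofs, both of which adapt known arguments.

\medskip

As a convention, Hilbert spaces are separable, $B(x, r)$ is the open ball in $V$, and $C$ denotes constants independent of the scale parameters. A quantity is \textit{negligible} if it is $O(r^{-k})$ for all $k$ as $r \to \infty$. A sequence of events holds with \textit{overwhelming probability} if the probability of its failure is negligible.


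\section{Statistical insulator}
\label{sec:statistical}

In this section, we fix the setting and formulate the group $\Kst$ by triples.

\subsection{Symmetry and disorder}

Let $V = \R^d$ with $d \ge 1$. We fix the following data.
\begin{itemize}
\item
A discrete group $G$ acting properly and cocompactly on $V$ by isometries. The linear part of $g$ is written $\bar{g}$.

\item
Homomorphisms $\phi, c : G \to \{ \pm 1 \}$ and a cocycle $\tau \in Z^2_{\mathrm{group}}(G; U(1)_\phi)$.

\item
A finite normal subgroup $G_0$ acting trivially on $V$. We put $\Gamma = G/G_0$.
\end{itemize}
A \textit{twisted representation} is a Hilbert space with operators $\rho(g)$, unitary or anti-unitary according to $\phi(g)$, such that $\rho(g)\rho(g') = \tau(g, g')\rho(gg')$. A bounded operator-valued function $a$ on a $\Gamma$-space is an \textit{even family} if $\rho(g)a(\omega)\rho(g)^{-1} = a(g\omega)$, and an \textit{odd family} if $\rho(g)a(\omega)\rho(g)^{-1} = c(g)a(g\omega)$.

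An element $z \in \Gamma$ is called a \textit{site}. It is placed at $z \cdot 0 \in V$ for the purpose of measuring distances. The space of disorder is $\Omega = \Xi^\Gamma$ with $\Xi = [0, 1]^m$, equipped with the product of Lebesgue measures and the action $(g\omega)_z = \omega_{g^{-1}z}$. We allow $m$ to increase, and refer to the added coordinates as \textit{new variables}. Other distributions of the single site disorder are obtained as functions on $\Xi$.

\begin{dfn}
A \textit{crystal} is a twisted representation $H$ with an equivariant projection-valued measure $P$ on $V$. The associated position operator is written $X$. A crystal is \textit{finite} if $P$ is supported on a finite union $\Lat$ of orbits and each $P_x = P(\{ x \})$ has finite rank. The \textit{entries} of an operator $a$ on a finite crystal are the operators $P_x a P_y$.
\end{dfn}

An operator $b$ has \textit{range} at most $r$ if $P(Q) b P(Q') = 0$ whenever $\mathrm{dist}(Q, Q') > r$. Cutting $V$ into cubes $Q$ of side $2r$, we then get
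\begin{align} \label{eq:blocks}
\lVert b \rVert &\le 3^d \sup_{Q, Q'} \lVert P(Q) b P(Q') \rVert, &
\lVert [f(X), b] \rVert &\le C r \, \mathrm{Lip}(f) \lVert b \rVert.
\end{align}
The second inequality follows from the first by subtracting a constant from $f$ on each block. It also holds for operator-valued $f$ whose values commute with $b$ and $P$.

\subsection{Quasi-local family}

Let $H$ be a finite crystal. We consider even or odd Borel families on $\Omega$, up to null sets. Besides the essential supremum $\lVert a \rVert$, we use the norm
$$
\lVert a \rVert_2^2 = \sum_{x \in \Lat/G} \frac{1}{\lvert G_x \rvert} \Ex \lVert a P_x \rVert_{\mathrm{HS}}^2.
$$
Rewriting it as a sum over the orbits in $\Lat \times \Lat$, we see $\lVert a^* \rVert_2 = \lVert a \rVert_2$. Hence $\lVert ab \rVert_2$ is bounded both by $\lVert a \rVert \lVert b \rVert_2$ and by $\lVert a \rVert_2 \lVert b \rVert$.

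\begin{dfn}
A family $a$ is \textit{$r$-local} if it has range at most $r$, and $aP_x$ and $P_xa$ depend only on the variables within distance $r$ of $x$. It is \textit{quasi-local} if its $\lVert \cdot \rVert_2$-distance to the $r$-local families is negligible.
\end{dfn}

\begin{lem} \label{lem:quasi_local}
Let $a$ be a quasi-local family.
\begin{itemize}
\item[(a)]
There are $r$-local families $\Phi_r(a)$, defined on all of $\Omega$ and linear in $a$, such that $\Phi_r(a^*) = \Phi_r(a)^*$, $\lVert \Phi_r(a)(\omega) \rVert \le 2^{d/2}\lVert a \rVert$, $\lVert \Phi_r(a) \rVert_2 \le \lVert a \rVert_2$, and $\lVert a - \Phi_r(a) \rVert_2$ is negligible.

\item[(b)]
Products of quasi-local families are quasi-local. If $a$ is self-adjoint and has a bounded inverse, then $a^{-1}$ and $\sgn(a)$ are quasi-local.
\end{itemize}
\end{lem}

\begin{proof}
For (a), we redefine $a$ on an invariant null set so that its bound holds everywhere. Let $\Ex_v$ integrate out the variables outside $B(v, r/2)$, and put
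$$
\Phi'_r(a) = \frac{1}{\mathrm{vol}\, B(0, r/4)} \int_V P(B(v, r/2)) \, \Ex_v(a) \, P(B(v, r/4)) \, dv.
$$
This is $r$-local, and the Cauchy-Schwarz inequality bounds its norm by $2^{d/2}\lVert a \rVert$. Each entry is an average of conditional expectations of the entry of $a$ and of zero, so $\Phi'_r$ contracts $\lVert \cdot \rVert_2$. It fixes the $(r/4)$-local families. Therefore $\Phi_r(a) = (\Phi'_r(a) + \Phi'_r(a^*)^*)/2$ has the required properties.

For (b), the product $ab$ is approximated by $\Phi_r(a)\Phi_r(b)$. Let $f(t)$ be $t^{-1}$ or $\sgn(t)$. Expanding $f(t)/t$ in powers of $1 - t^2/\lVert a \rVert^2$, we get odd polynomials $p_n$ of degree at most $2n+1$, with coefficients at most $C^n$, such that $\lVert f(a) - p_n(a) \rVert \le Cq^n$ with $q < 1$. Then
$$
\lVert f(a) - p_n(\Phi_r(a)) \rVert_2 \le C q^n + C^n \lVert a - \Phi_r(a) \rVert_2.
$$
For a fixed $k$ and $n = \lceil k \log r \rceil$, the right hand side is $O(r^{k \log q})$, and $p_n(\Phi_r(a))$ is $r^2$-local for large $r$. Since $k$ is arbitrary, $f(a)$ is quasi-local.
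\end{proof}

\subsection{Triple}

\begin{dfn}
An \textit{admissible} family is an odd self-adjoint quasi-local family with a bounded inverse. It is a \textit{gradation}, or a \textit{statistical insulator}, if its square is $1$. A \textit{homotopy} is a path $a_t$ of admissible families which is continuous in $\lVert \cdot \rVert_2$, is quasi-local uniformly in $t$, and has $\lVert a_t \rVert$ and $\lVert a_t^{-1} \rVert$ bounded. We then write $a_0 \sim a_1$.
\end{dfn}

The linear path shows $a \sim \sgn(a)$. By the polynomial approximation in Lemma \ref{lem:quasi_local}, $\sgn$ turns a homotopy into a homotopy of gradations.

\begin{dfn}
A \textit{triple} $(H, \eta_0, \eta_1)$ consists of a finite crystal and two gradations. We define $\Kst$ to be the quotient of the monoid of isomorphism classes of triples by the submonoid of those with $\eta_0 \sim \eta_1$.
\end{dfn}

We write $[\eta_0, \eta_1]$ for the class of a triple, and put $[a_0, a_1] = [\sgn a_0, \sgn a_1]$ for admissible families. The rotation homotopies used in \cite[\S 4.3]{G} show that $\Kst$ is a group in which $[\eta_0, \eta_1] + [\eta_1, \eta_2] = [\eta_0, \eta_2]$. By definition, $[\eta_0, \eta_1] = 0$ if and only if $\eta_0 \oplus \zeta \sim \eta_1 \oplus \zeta$ for some gradation $\zeta$.

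The next proposition shows that this notion covers the usual criterion for a mobility gap, namely the fractional moment bound \cite{A-M}. It is not used in the later proofs.

\begin{prop} \label{prop:mobility_gap}
Let $h_t$, $t \in [0, 1]$, be a norm-continuous path of odd self-adjoint $r_0$-local families. Suppose that there are $0 < s < 1$ and $C, \mu > 0$ such that
$$
\Ex \lVert P_x (h_t - iy)^{-1} P_{x'} \rVert^s \le C e^{-\mu \lvert x - x' \rvert}
$$
for all $t$, $x, x' \in \Lat$ and real $y \neq 0$. Then $\sgn(h_t)$ is a homotopy of gradations.
\end{prop}

\begin{proof}
Put $h = h_t$ and $R_y = (h - iy)^{-1}$. Letting $y \to 0$ in $yP_xR_yP_x$, we see that $\Ker h = 0$ almost surely. Hence $\sgn(h)$ is the principal value of $\pi^{-1} \int R_y \, dy$.

Let $h'$ be either $h_{t'}$, or $h$ with the variables outside $B(x, r)$ resampled. Put $\delta = \lVert h_t - h_{t'} \rVert^{s/2}$ in the first case, and $\delta = e^{-\mu r/4}$ in the second. The identity $R_y - R'_y = R_y(h' - h)R'_y$ and the Cauchy-Schwarz inequality give $\Ex \lVert P_x(R_y - R'_y)P_{x'} \rVert^{s/2} \le C\delta$. We also have $\lVert R_y - R'_y \rVert \le C m(y)$, where $m(y) = \min(\lvert y \rvert^{-1}, y^{-2})$. Therefore
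$$
\Ex \lVert P_x(R_y - R'_y)P_{x'} \rVert \le C \delta \, m(y)^{1 - s/2},
$$
which is integrable in $y$. For $x \neq x'$, we have $\lVert P_xR_yP_{x'} \rVert \le Cm(y)$, so the same bound holds for $\Ex \lVert P_xR_yP_{x'} \rVert$ with $\delta = e^{-\mu \lvert x - x' \rvert/2}$. Thus the entries of $\sgn(h_t)$ are continuous in $t$, depend exponentially weakly on distant variables, and decay exponentially, all in mean. As the entries are bounded, the same is true in mean square.
\end{proof}

\begin{rem}
What we classify is a family as a function of the independent variables, and not only its law. Along a homotopy, localized states may cross the Fermi level. Hence the filling is not an invariant, and neither are the filling anomalies retained in \cite{CMAB}.
\end{rem}


\section{Localizer and the Bott periodicity}
\label{sec:localizer}

This section deals with families which are gapped for all configurations in a compact space. We introduce two $K$-groups, and identify them by an explicit local formula.

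\subsection{Pair}

A \textit{subshift} is a closed invariant subset $S \subset A^\Gamma$, where $A$ is a finite set. For any crystal $H$, let $\A$ be the norm closure of the families $a$ on $S$ of finite range such that $P(B)a(s)$ is norm-continuous in $s$ for bounded $B \subset V$. An element of $\A$ is \textit{locally compact} if it is a limit of such families with $P(B)a(s)$ compact. We use the same terms for operators between two crystals. A family on $S$ is \textit{local} if $H$ is finite, the range is finite, and each entry depends on finitely many coordinates of $s$.

A \textit{Clifford module} is a twisted representation $\E$ with skew-adjoint operators $\gamma(v)$, linear in $v \in V$, such that $\gamma(v)^2 = -\lvert v \rvert^2$ and $\rho(g)\gamma(v)\rho(g)^{-1} = c(g)\gamma(\bar{g}v)$. We write $\gamma_j$ for the values on the standard basis.

\begin{dfn}
\begin{itemize}
\item[(a)]
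A \textit{pair} over a subshift $S$ consists of a crystal and odd self-adjoint invertible $h_0, h_1 \in \A$ whose difference is locally compact.

\item[(b)]
Let $W$ be a locally compact Hausdorff space with a proper cocompact $\Gamma$-action. A \textit{Clifford pair} over $W$ consists of a Clifford module and norm-continuous odd families $M_0, M_1$ on $W$, which are self-adjoint, invertible, anti-commute with $\gamma$, and have compact difference.

\item[(c)]
In both cases, a pair is \textit{degenerate} if its two members are equal. Two pairs are \textit{equivalent} if, after degenerate pairs are added, they are isomorphic to the ends of a norm-continuous path of pairs. We write $\K(S)$ and $\K^V(W)$ for the sets of equivalence classes.
\end{itemize}
\end{dfn}

These are groups under the direct sum, the inverse being the exchange of the members. The group $\K^V(W)$ is a homotopy invariant functor of $W$. A pair is called \textit{normal} if its second member is a constant involution $\epsilon$, required to commute with $P$ in case (a).

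\begin{lem} \label{lem:normal_form}
The first two claims hold for both kinds of pairs.
\begin{itemize}
\item[(a)]
Let $(h_0, h_1)$ and $(h'_0, h'_1)$ be pairs, and $J$ an even isometry, which lies in $\A$ or is norm-continuous and intertwines $\gamma$. If $h_iJ = Jh'_i$ and $(h_0 - h_1)(1 - JJ^*) = 0$, then the two pairs are equivalent.

\item[(b)]
To each pair $p$ one can associate an equivalent normal pair $n(p)$, compatibly with restrictions. If the class of $p$ is zero, then some $n(p) \oplus (\epsilon', \epsilon')$ is joined to a degenerate pair through normal pairs.

\item[(c)]
Every class in $\K(S)$ is represented by a local normal pair $(h, \epsilon)$ with $\lVert h^2 - 1 \rVert$ as small as we like. If the class of a local pair $(h_0, h_1)$ is zero, then $h_0 \oplus h$ and $h_1 \oplus h$ are joined, for some local $h$, by a piecewise linear path of invertible odd self-adjoint local families.
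\end{itemize}
\end{lem}

\begin{proof}
For (a), consider the pair $(h_0 \oplus h'_1, h_1 \oplus h'_0)$. We conjugate its first member by the rotation which exchanges the image of $J$ with the second summand. The rotation commutes with $h_0 \oplus h'_0$, so this is a path of pairs. It ends at a degenerate pair.

For (b), we deform $h_i$ to $\eta_i = \sgn(h_i)$. Let $\bar{H}$ be $H$ with $\rho(g)$ replaced by $c(g)\rho(g)$, and $\gamma$ by $-\gamma$ if it is present. The exchange $\epsilon$ of the summands of $H \oplus \bar{H}$ is odd, and anti-commutes with $a = \eta_1 \oplus (-\eta_1)$. The even unitaries $\cos t + \epsilon a \sin t$ conjugate $a$ into $\epsilon$ at $t = \pi/4$. Conjugating the pair $(\eta_0 \oplus (-\eta_1), a)$ by them, we get $n(p)$. The construction $n$ is additive, takes paths to paths, and takes degenerate pairs to $(\epsilon, \epsilon)$. This gives the second claim.

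For (c), we push $P$ forward along an equivariant Borel map, at bounded distance from the identity, from $V$ to a finite union of orbits. By (a), this does not change the class. If the crystal contains a given finite crystal, we choose a map fixing its points. Since the stabilizers are finite, the crystal is now exhausted by finite crystals which are invariant under $\epsilon$. Let $\Pi_n$ be their projections. For a normal pair $(\epsilon + k, \epsilon)$, or a compact path of them, $\Pi_n k \Pi_n$ converges to $k$ uniformly. Hence normal pairs and the paths in (b) can be compressed to finite crystals. On a finite crystal, the local families are dense in $\A$. These facts imply both claims.
\end{proof}

\begin{rem} \label{rem:Freed_Moore}
By (b), $\K^V(W)$ consists of the stable homotopy classes of gradations in the sense of \cite[\S 4.1]{G} on $W//G$, with $Cl_{d, 0}$ replaced by the Clifford algebra of $V$. If all $\bar{g}$ are trivial, this is the group ${}^\phi\K^{(\tau, c) + d}(W//G)$ of \cite{G}. In general, the Morita equivalence in \cite[\S 3.6]{G} trades the action on the Clifford algebra for the twist associated to $V$. We use only the definition above, and the known values on a point.
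\end{rem}

An equivariant Borel map $u : \Omega \to S$ is called \textit{quasi-local} if $u(\omega)_1$ agrees, with overwhelming probability, with a function of the variables within distance $r$ of the site $1 \in \Gamma$. By Lemma \ref{lem:normal_form} (c), we get a homomorphism
$$
u^* : \K(S) \to \Kst, \qquad [h_0, h_1] \mapsto [h_0 \circ u, h_1 \circ u] \quad (\mbox{$h_i$ local}).
$$
It is constant along a path $u_t$ which is continuous in probability and quasi-local uniformly in $t$.

\subsection{Localizer}

Let $\Lambda$ be the real exterior algebra of $V$, $\sigma$ its parity operator, and $e(v)$ the exterior multiplication. We put $\kappa(v) = e(v) + e(v)^*$ and $\gamma^\Lambda(v) = e(v) - e(v)^*$. These anti-commute with each other and with $\sigma$. For a crystal $H$, the space $H \otimes_\R \Lambda$ is a Clifford module by $\gamma^\Lambda$, where $g$ acts by $\rho(g) \otimes \bar{g}$ if $c(g) = 1$ and by $\rho(g) \otimes \bar{g}\sigma$ otherwise.

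We put $\n(v) = v/(1 + \lvert v \rvert^2)^{1/2}$, and fix a smooth radial $\chi : V \to [0, 1]$ supported in $B(0, 1)$ with $\chi(0) = 1$. The \textit{localizer} of a self-adjoint operator $h$, at $x \in V$ and scale $\ell$, is
$$
\Loc = \kappa(\n) + \chi h \chi \sigma,
\qquad \mbox{where $\n$ and $\chi$ are evaluated at $(x - X)/\ell$.}
$$
It is a bounded variant of the operator in \cite{L-S}. It anti-commutes with $\gamma^\Lambda$, is norm-continuous in $x$, and involves $h$ only on $B(x, \ell)$. If $h$ is an odd family, so is $\Loc$. Squaring, we find
\begin{equation} \label{eq:square}
\Loc^2 = \lvert \n \rvert^2 + \chi^2 h^2 \chi^2
+ O\Big( \sum_j \lVert [\n_j, h] \rVert + \lVert h \rVert \lVert [\chi, h] \rVert \Big).
\end{equation}
Since $\lvert \n \rvert^2 + \delta^2 \chi^4$ is bounded below for $\delta > 0$, the estimate \eqref{eq:blocks} gives:

\begin{lem} \label{lem:localizer}
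For $C, \delta > 0$, there is $t_0 > 0$ with the following property. If $h$ has range at most $t_0\ell$, $\lVert h \rVert \le C$, and $\lVert h\psi \rVert \ge \delta \lVert \psi \rVert$ for all $\psi$ supported in $B(x, \ell)$, then $\Loc$ is invertible.
\end{lem}

For a pair over $S$, the error in \eqref{eq:square} tends to zero as $\ell \to \infty$. Taking the localizers of the two members at a large scale, we get a homomorphism
$$
\beta : \ \K(S) \to \K^V(S \times V).
$$
Conversely, let $(M_0, M_1)$ be a Clifford pair over $S \times V$. On the crystal $L^2(V; \E)$, we put
\begin{equation} \label{eq:quantization}
N = (1 - \hbar^2 \nabla^2)^{-1/4}, \qquad
F = \hbar \sum_j \gamma_j \partial_j N^2, \qquad
h_i = F + N M_i N.
\end{equation}
The operators $F$ and $N$ are Fourier multipliers with uniformly continuous symbols, and hence are limits of operators of finite range. The difference $h_0 - h_1$ is locally compact. Since $M_i$ is uniformly continuous, \eqref{eq:blocks} shows $h_i^2 = F^2 + N^2M_i^2N^2 + o(1)$ as $\hbar \to 0$. In view of $F^2 + N^4 = 1$, the $h_i$ are invertible for small $\hbar$. This defines a homomorphism $\alpha : \K^V(S \times V) \to \K(S)$, natural in $S$.

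\begin{thm}[Bott periodicity] \label{thm:bott}
The maps $\alpha$ and $\beta$ are inverse to each other.
\end{thm}

This is a form of Kasparov's equivariant Bott periodicity \cite{Kas}, and the relation of localizers to $KK$-theory is studied in \cite{Kaad}. Since we need the particular formula $\beta$ with all twists present, a direct proof is given in Appendix \ref{sec:bott}.


\section{Pattern complex and the invariant}
\label{sec:invariant}

In this section, we prove a filling lemma for complexes of patterns, and use it to define $\nu$.

\subsection{Pattern complex}

We fix a $\Gamma$-invariant triangulation of $V$. For $x \in V$, the \textit{window} $Z_R(x)$ is the set of sites within distance $R$ of the smallest simplex containing $x$. It can only shrink when we pass to a face. We always take $R$ so large that the windows are non-empty.

\begin{dfn}
For a subshift $S$, we put $\Pat_R(S) = \{ (x, s|_{Z_R(x)}) \mid x \in V, \ s \in S \}$. We also put
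$$
\Pat_R = \{ (x, w) \mid x \in V, \ \mbox{$w : Z_R(x) \to \N$ is injective} \}.
$$
These are $d$-dimensional complexes. A cell is a simplex together with a pattern on its window, and its faces carry the restricted patterns. The \textit{size} of a $\Gamma$-subcomplex is the number of orbits of cells.
\end{dfn}

The values of $w$ are called \textit{names}. The group $\Gamma$ moves the sites and leaves the names fixed. Since $w$ is injective, $\Gamma$ permutes the cells of $\Pat_R$ freely. There are restriction maps $\Pat_R \to \Pat_{R'}$ for $R' \le R$, and projections $\iota : S \times V \to \Pat_R(S)$. A map into a pattern complex is continuous if its point $x$ varies continuously and its pattern is locally the restriction of a fixed configuration.

\begin{lem}[filling] \label{lem:filling}
There is a constant $C$ with the following property. Let $R$ be large, and $W \subset \Pat_R$ a $\Gamma$-subcomplex of size $n \ge 1$. Then the image of $W$ in $\Pat_{R/C}$ lies in a $\Gamma$-subcomplex $W'$ of size at most $nR^C$, such that any map from a sphere of dimension at most $d-1$ to $W$ becomes null-homotopic in $W'$.
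\end{lem}

\begin{proof}
The null-homotopies need not be equivariant, so we may work with boxes. We choose a subgroup $\Z^d \subset \Gamma$ of finite index acting by translations, linear coordinates in which it is the standard lattice, and a $\Z^d$-equivariant map $z \mapsto (z_1, \ldots, z_d)$ from $\Gamma$ to $\Z^d$. For an integer $l$, we put
$$
Z^\square(x) = \{ z \in \Gamma \mid \lvert z_j - x_j \rvert < l \mbox{ for all $j$} \}.
$$
For a suitable $C$ and $l$ comparable to $R$, we have $Z_{R/C}(x) \subset Z^\square(x) \subset Z_R(x)$. The injective patterns on $Z^\square(x)$ form a complex $\Pat^\square$ over the unit cubical structure of $V$, and the restriction factors as $\Pat_R \to \Pat^\square \to \Pat_{R/C}$. Let $W^\square$ be the smallest subcomplex containing the image of $W$.

We choose $w_* : \Gamma \to \N$ which is periodic under $10l\Z^d$, is injective on a period cell, and avoids the finitely many names used in $W$. Its restrictions form a copy $V_*$ of $V$ in $\Pat^\square$. Let $k : \R \to \R$ be continuous and non-decreasing, with $k(t+1) = k(t) + 1$ and $k = 0$ on $[-1/3, 1/3]$. Let $b : \R \to [0, 1]$ be continuous and $1$-periodic, with $b(0) = 1$ and $b = 0$ on $[1/4, 3/4]$. We apply $k$ to $x$ coordinatewise. Then $(x, w) \mapsto (k(x), w|_{Z^\square(k(x))})$ is homotopic to the identity of $W^\square$ within closed cells.

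We continue this homotopy by moving $(x, w)$ to $(x', w')$, where $t \in [0, 1]$ and
$$
x'_j = k(x_j) + 2lt \, b(x_j), \qquad
w' = \begin{cases}
w & \mbox{on $Z^\square(x') \cap Z^\square(k(x))$}, \\
w_* & \mbox{on the rest of $Z^\square(x')$}.
\end{cases}
$$
The pattern $w'$ is injective. To see the continuity on a closed cell near a point $x^0$, let $J$ be the set of $j$ with $\mathrm{dist}(x^0_j, \Z) < 1/3$. Near $x^0$, the number $k(x_j)$ is constant for $j \in J$, and $x'_j = k(x_j)$ for $j \notin J$. Hence a site $z \in Z^\square(x')$ belongs to $Z^\square(k(x))$ if and only if $\lvert z_j - k(x^0_j) \rvert < l$ for all $j \in J$. This condition does not involve $x$ or $t$, so $w'$ is locally the restriction of a fixed configuration.

If $x$ lies in the cubical $(d-1)$-skeleton, some $x_j$ is an integer. At $t = 1$, we then have $x'_j = x_j + 2l$, the two boxes are disjoint, and $w' = w_*$. Thus the $(d-1)$-skeleton of $W^\square$ is carried into the contractible space $V_*$. By cellular approximation, all the spheres in question become null-homotopic.

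The construction is equivariant under $10l\Z^d$. For this group, $W^\square$ has $O(nl^d)$ orbits of cells, and $V_*$ has $O(l^d)$. The track of each cell meets $O(l^d)$ cells. We can therefore take $W'$ to be the $\Gamma$-subcomplex generated by the images of these tracks and of $V_*$.
\end{proof}

Applying the lemma $d$ times, and extending a map over one more dimension of cells at each step, we get:

\begin{cor} \label{cor:extension}
For $W$ as above, there is a $\Gamma$-subcomplex $W' \subset \Pat_{R/C^d}$ of size at most $nR^{Cd}$ containing the image of $W$ such that:
\begin{itemize}
\item[(a)]
There is a $\Gamma$-map $Y^d \to W'$.

\item[(b)]
Any two $\Gamma$-maps to $W$ from a free $\Gamma$-complex of dimension at most $d-1$ become $\Gamma$-homotopic in $W'$.
\end{itemize}
\end{cor}

\subsection{The invariant}

From now on, $r$ runs over large powers of $2$. We choose a random element $\theta \in \Xi^\N$ with independent uniform coordinates. For an injective pattern $w$, the pattern $\theta \circ w$ has exactly the law of the disorder on the window.

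An \textit{approximant} of an admissible family $a$ is a sequence of odd self-adjoint $O(r)$-local families $a_r$, bounded uniformly in $r$ and $\omega$, such that $\lVert a - a_r \rVert_2$ is negligible. An example is $\Phi_r(a)$.

\begin{lem}[sampling] \label{lem:sampling}
Let $a_0, a_1$ be admissible families on a finite crystal, with approximants $a_{i, r}$. Let $W_r \subset \Pat_R$ be $\Gamma$-subcomplexes, where $R \ge 10r^2$, whose size is polynomial in $r$. With overwhelming probability, the localizers of $a_{i, r}(\theta \circ w)$ at $x$ and scale $\ell$ are invertible for all $(x, w) \in W_r$ and $r^2 \le \ell \le 4r^2$. They then define a class
$$
\xi_r(\theta) \in \K^V(W_r).
$$
The classes given by two choices of approximants agree with overwhelming probability.
\end{lem}

\begin{proof}
The localizers read only the sites in the window. Let $b_r$ be any sequence of $O(r)$-local families with negligible $\lVert b_r \rVert_2$. By Chebyshev's inequality and a union bound over the orbits of cells, it holds with overwhelming probability that
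\begin{equation} \label{eq:sampling}
\lVert b_r(\theta \circ w) P(B(x, 4r^2)) \rVert \le 1/r \quad \mbox{for all $(x, w) \in W_r$}.
\end{equation}
For $b_r = \Phi_r(a_i^{-1})a_{i, r} - 1$, this gives the lower bound needed in Lemma \ref{lem:localizer}, with $\delta$ independent of $r$. For $b_r = a_{i, r} - a'_{i, r}$, it shows that the bound persists, with $\delta/2$, along the linear path between two approximants.
\end{proof}

A \textit{probe} is a sequence of $\Gamma$-maps $f_r : Y^d \to \Pat_{r^3}$ whose images lie in subcomplexes of polynomial size. Probes exist by Corollary \ref{cor:extension} (a), applied to one orbit of vertices.

\begin{prop} \label{prop:invariant}
There is a unique $\nu(a_0, a_1) \in \K^V(Y^{d-1})$ such that, for any probe and approximants,
$$
f_r^*\xi_r(\theta)|_{Y^{d-1}} = \nu(a_0, a_1)
$$
with overwhelming probability. This defines a homomorphism from $\Kst$ to the image of $\K^V(Y^d) \to \K^V(Y^{d-1})$.
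\end{prop}

\begin{proof}
Write $\nu_r(f)$ for the left hand side. It is a locally constant function of finitely many matrices, and hence a random variable with countably many values.

Let $f$ and $f'$ be probes. We apply Corollary \ref{cor:extension} (b) to the union of their subcomplexes, and Lemma \ref{lem:sampling} to the resulting $W'$. This is possible since $r^3/C^d \ge 10r^2$. It follows that $\nu_r(f) = \nu_r(f')$ with overwhelming probability. Because $a_{i, 2r}$ is also an approximant, and $f_{2r}$ restricts to a probe, the same argument gives $\nu_r(f) = \nu_{2r}(f)$ with overwhelming probability.

Now let $f'$ be obtained from $f$ by changing the names to a disjoint set of names. Then $\nu_r(f)$ and $\nu_r(f')$ are independent and equally distributed. The probability that they agree is at most the largest probability of a single value. Hence $\nu_r(f)$ takes one value with overwhelming probability. By the comparison with $2r$, this value is eventually constant. We call it $\nu(a_0, a_1)$.

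Clearly $\nu$ is additive, vanishes if $a_0 = a_1$, and takes values in the stated image. Consider a homotopy of $(a_0, a_1)$ with the approximants $\Phi_r(a_{i, t})$. All the estimates above are uniform in $t$. So there is one $r$ for which $\nu_r(f)$ equals $\nu$ with probability at least $9/10$ for every $t$. For this $r$, the approximants are $\lVert \cdot \rVert_2$-continuous in $t$. Hence \eqref{eq:sampling} holds, with probability close to one, for their difference at nearby times, and the two values of $\nu_r(f)$ then agree. Thus $\nu$ is locally constant in $t$, and descends to $\Kst$.
\end{proof}

\subsection{Invariant of a uniformly gapped family}

\begin{lem} \label{lem:continuity}
If a class in $\K^V(\Pat_R(S))$ vanishes on $S \times V$, then it vanishes on $\Pat_{R'}(S)$ for all large $R'$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:normal_form} (b), we have a null-homotopy of the form $\epsilon + k(s, x, t)$. We choose a compactly supported continuous $\psi \ge 0$ on $V$ with $\sum_{g \in \Gamma} \psi(g^{-1}x) = 1$, and a map $\pi : S \to S$ which is close to the identity and depends on finitely many coordinates. Then $\sum_g \psi(g^{-1}x) \, k(g\pi(g^{-1}s), x, t)$ is an odd family which is uniformly close to $k$ and factors through $\Pat_{R'}(S)$ for large $R'$. Linear paths at the two ends complete it to a null-homotopy.
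\end{proof}

\begin{prop} \label{prop:computation}
Let $u : \Omega \to S$ be quasi-local, and $\xi \in \K^V(\Pat_R(S))$. Then there is a $\Gamma$-map $f : Y^d \to \Pat_R(S)$ such that
$$
\nu(u^*\alpha(\iota^*\xi)) = f^*\xi|_{Y^{d-1}}.
$$
\end{prop}

\begin{proof}
We represent $\alpha(\iota^*\xi)$ by a local pair $(h_0, h_1)$ with $\lVert h_i^2 - 1 \rVert \le 3^{-d}/2$. We extend $h_i$ to a local self-adjoint family on the full shift, setting an entry to zero when the pattern it reads does not occur in $S$. By \eqref{eq:blocks} and Lemma \ref{lem:localizer}, there are $\ell_0$ and $R' \ge R$ with the following property. For $\ell \ge \ell_0$, the localizer of $h_i(s)$ at $x$ and scale $\ell$ is invertible, provided that $s|_{Z_{R'}(y)}$ occurs in $S$ for all $y \in B(x, \ell)$.

After $R'$ is increased, the localizers at scale $\ell_0$ define a class on $\Pat_{R'}(S)$. Its pull-back to $S \times V$ is $\beta\alpha(\iota^*\xi) = \iota^*\xi$ by Theorem \ref{thm:bott}. By Lemma \ref{lem:continuity}, we may assume that this class is the pull-back of $\xi$.

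Let $u_r$ be equivariant maps to the full shift which read the variables within distance $r$ and approximate $u$. Then $h_i \circ u_r$ is an approximant of $h_i \circ u$. Take a probe $f_r$. With overwhelming probability, for all $(x, w)$ in its subcomplex and $y \in B(x, r^2)$, the pattern of $u_r(\theta \circ w)$ on $Z_{R'}(y)$ occurs in $S$. In this case, $(x, w) \mapsto (x, u_r(\theta \circ w))$ is a $\Gamma$-map to $\Pat_{R'}(S)$, and the localizers remain invertible as the scale decreases from $r^2$ to $\ell_0$. So $\xi_r(\theta)$ is the pull-back of $\xi$ under this map. Composing it with $f_r$, for a suitable $r$ and $\theta$, we get $f$.
\end{proof}


\section{Removal of defects}
\label{sec:defects}

In this section, we deform any statistical insulator to one which comes from a subshift of polynomial complexity.

\subsection{Random tiling}

\begin{lem} \label{lem:tiling}
For large $R$, there are a subshift $S_R$, whose alphabet is a finite set of names, and a quasi-local map $u : \Omega \to S_R$ reading only new variables, such that:
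\begin{itemize}
\item[(a)]
Each $s \in S_R$ is injective on the sets of diameter at most $5R$, and the subcomplex $\Pat_R(S_R) \subset \Pat_R$ has size at most $R^C$.

\item[(b)]
Each $s \in S_R$ determines equivariantly a partition of $\Gamma$ into tiles of diameter at most $2R$, each having one marked site. The mark of the tile of $z$ can be read from $s_z$. A ball of radius $R$ meets at most $C$ tiles.
\end{itemize}
\end{lem}

\begin{proof}
Consider the maximal sets of sites with mutual distances greater than $R$, whose elements we call marks. We color them so that marks within distance $7R$ have different colors. By a volume estimate, any greedy coloring uses at most $C$ colors. We assign each site $z$ to its nearest mark $m$, breaking ties by a fixed total order on the elements $z^{-1}m$. The name of $z$ consists of the color of $m$ and of $m^{-1}z$. Let $S_R$ be the set of the configurations so obtained with at most $C$ colors.

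Two sites of the same name within distance $5R$ have the same mark, and hence coincide. The pattern on $Z_R(x)$ is determined by the positions and colors of the boundedly many marks within distance $3R$ of $x$. This proves (a) and (b).

To define $u$, we visit the sites in the increasing order of new variables. A site becomes a mark unless there is an earlier mark within distance $R$, and then takes the least available color. The outcome at $z$ is found by following the paths from $z$, with steps of length at most $7R$, along which the variables decrease. Such a path of $n$ steps exists with probability at most $D^n/n!$, where $D$ depends on $R$ only. So $u$ is defined almost surely and is quasi-local.
\end{proof}

\subsection{Reduction to a subshift}

\begin{prop} \label{prop:reduction}
Let $\eta$ be a gradation, $h = \Phi_r(\eta)$ and $R = r^3$. With overwhelming probability, $\theta$ has the following property. The local family $h^\theta(s) = h(\theta \circ s)$ on $S_R$ satisfies $\lVert (h^\theta)^2 - 1 \rVert \le C/r$, and $\eta \sim h^\theta \circ u$.
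\end{prop}

\begin{proof}
We repeatedly use the Schur test: An operator of range $O(r)$ whose entries have norm at most $r^{-d-1}$ has norm $O(1/r)$.

\smallskip

\textit{Step 1: the choice of $\theta$.}
Call $y \in \Lat$ a \textit{defect} of a configuration $\omega$ if
$$
\lVert (h(\omega)^2 - 1)P_y \rVert > r^{-d-1}.
$$
This depends on the variables within distance $2r$ of $y$, and has negligible probability. Given $s \in S_R$, $\theta$ and $\omega$, a \textit{mixture} is a configuration which equals $\theta \circ s$ on some tiles and $\omega$ on the others. Call $y$ \textit{dangerous} if it is a defect of some mixture.

Fix $s$ and $y$. There are boundedly many mixtures near $y$. Since $s$ is injective there, each of them has the law of the disorder when $\theta$ and $\omega$ are independent. Hence $y$ is dangerous with probability at most $p_r$, where $p_r$ is negligible and independent of $(s, y)$. Up to the action of $G$, there are only polynomially many local types of $(s, y)$. By Markov's inequality, $\theta$ satisfies
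\begin{equation} \label{eq:theta}
\mathbb{P}_\omega(\mbox{$y$ is dangerous}) \le p_r^{1/2} \quad \mbox{for all $s$ and $y$}
\end{equation}
with overwhelming probability. We fix such a $\theta$. Then $\theta \circ s$ has no defect, since a defect of it would be dangerous for every $\omega$. This gives $\lVert (h^\theta)^2 - 1 \rVert \le C/r$.

\smallskip

\textit{Step 2: pasting the samples.}
Let $s$ now be the random configuration given by $u$. We attach a further new variable to each tile through its mark. Let $\omega^t$ be the mixture which equals $\theta \circ s$ exactly on the following tiles: those within distance $2r$ of a dangerous point, and those whose variable is at most $t$.

A point which is not dangerous is not a defect of $\omega^t$. A dangerous point sees only $\theta \circ s$, so it is not a defect either. Hence $\lVert h(\omega^t)^2 - 1 \rVert \le C/r$ for all $t$. The path $h(\omega^t)$ is continuous in $\lVert \cdot \rVert_2$, and is uniformly quasi-local because $u$ is quasi-local. Putting $h' = h(\omega^0)$, we get $h' \sim h^\theta \circ u$. It remains to show $\eta \sim h'$.

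\smallskip

\textit{Step 3: clusters.}
Put $r_n = 2^nr$, $b_0 = h - h'$, and $b_n = \Phi_{r_n}(\eta) - \Phi_{r_{n-1}}(\eta)$ for $n \ge 1$. Then $\eta - h' = \sum_n b_n$ in $\lVert \cdot \rVert_2$, and almost surely in each entry. Call $y \in \Lat$ \textit{$0$-bad} if $b_0P_y \neq 0$, and \textit{$n$-bad} if $\lVert b_nP_y \rVert > r_n^{-d-1}$ for $n \ge 1$. A $0$-bad point lies within distance $3R$ of a dangerous point.

Put $R_n = 2^{n+2}R$. Conditionally on $s$, the event that $y$ is $n$-bad depends on the variables within distance $R_n$ of $y$. By \eqref{eq:theta}, Chebyshev's inequality and $R_n \le 4r_n^3$, its probability is at most $C_k R_n^{-k}$ for every $k$. The constants $C_k$ are independent of $r$, $n$, $\theta$ and $s$.

A \textit{cluster} is a connected component of the union of the balls $B(y, R_n)$ over the $n$-bad points $y$ and all $n$. For large $r$, Lemma \ref{lem:percolation} applies conditionally on $s$. It shows that the clusters are bounded, and that the cluster of a point is computed from $s$ and $\omega$ within distance $4L$, except on an event of probability $O(L^{-\infty})$.

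For $n \ge 1$, let $b''_n$ be obtained from $b_n$ by deleting the entries between two $n$-bad points. Since $b_n$ is self-adjoint, the remaining entries have norm at most $r_n^{-d-1}$. Thus $e = \sum_{n \ge 1} b''_n$ has norm $O(1/r)$. It is quasi-local, because $b''_n$ is $2r_n$-local and $\lVert b''_n \rVert_2 \le \lVert b_n \rVert_2$. Therefore
$$
k = \eta - h' - e
$$
is a bounded, odd, self-adjoint and quasi-local family, whose non-zero entries join bad points of one cluster. The linear path shows $\eta \sim \eta - e = h' + k$.

\smallskip

\textit{Step 4: switching off the clusters.}
To each cluster, we attach the maximum of new variables over its sites. Let $q_t$ be the projection onto the points in the clusters whose attached value exceeds $t$. It commutes with $k$, and we put
$$
a_t = h' + q_tk.
$$
By Step 3, $a_t$ is quasi-local uniformly in $t$. The attached values have no atoms, so $a_t$ is continuous in $\lVert \cdot \rVert_2$, with $a_0 = h' + k$ and $a_1 = h'$.

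To bound $a_t^{-1}$, let $\vartheta(x) = \frac{\pi}{2}\min(1, D(x)/R)$, where $D(x)$ is the distance to the bad points in the clusters selected by $q_t$. Put $f_1 = \cos\vartheta(X)$ and $f_2 = \sin\vartheta(X)$. Bad points in different clusters are more than $R$ apart. Hence $f_1$ and $f_2$ commute with $k$, and
$$
a_tf_1 = (h' + k)f_1, \qquad a_tf_2 = h'f_2, \qquad
\lVert [f_j, a_t] \rVert = \lVert [f_j, h'] \rVert \le Cr/R.
$$
Both $h' + k$ and $h'$ are bounded below by $1/2$. Thus $\lVert f_ja_t\psi \rVert \ge \lVert f_j\psi \rVert/2 - Cr^{-2}\lVert \psi \rVert$ for $j = 1, 2$. Since $f_1^2 + f_2^2 = 1$, we get $\lVert a_t\psi \rVert \ge \lVert \psi \rVert/4$ for large $r$. So $a_t$ is a homotopy, and the proof is complete.
\end{proof}


\section{Classification}
\label{sec:classification}

We now prove Theorem \ref{thm:main}, and then make its right hand side explicit.

\subsection{Proof of the main theorem}

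The following lemma expresses that zero-dimensional decorations can be switched off at random.

\begin{lem} \label{lem:top_cell}
Let $W = \Pat_R(S_R)$, and let $u$ be as in Lemma \ref{lem:tiling}. If $\xi \in \K^V(W)$ vanishes on the $(d-1)$-skeleton, then $u^*\alpha(\iota^*\xi) = 0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:normal_form} (b) and the equivariant homotopy extension property, $\xi$ is represented by a normal pair $(M, \epsilon)$ with $M = \epsilon$ on the $(d-1)$-skeleton. The set $D$ of $d$-cells of $W$ is a free $\Gamma$-set with finitely many orbits. So $S' = S_R \times \{ 0, 1 \}^D$ is a subshift. For $(s, b) \in S'$, we put $M'(s, b, x) = M(\iota(s, x))$ if $\iota(s, x)$ lies in an open $d$-cell $\Delta$ with $b_\Delta = 1$, and $M'(s, b, x) = \epsilon$ otherwise. Then $(M', \epsilon)$ is a Clifford pair over $S' \times V$. The class $\alpha[M', \epsilon] \in \K(S')$ restricts to $0$ where $b \equiv 0$, and to $\alpha(\iota^*\xi)$ where $b \equiv 1$.

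We attach independent new variables to the cells in $D$ equivariantly. Let $u_t : \Omega \to S'$ be given by $u$ and by the indicators of the events that these variables are less than $t$. This path is continuous in probability and uniformly quasi-local. Hence $0 = u_0^*\alpha[M', \epsilon] = u_1^*\alpha[M', \epsilon] = u^*\alpha(\iota^*\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The complex $\Pat_R(S_R)$ is free and $d$-dimensional, while $Y^d$ is $(d-1)$-connected. So there is a cellular $\Gamma$-map $q : \Pat_R(S_R) \to Y^d$.

To see the surjectivity, fix a large $R$ and take $\xi \in \K^V(Y^d)$. By Proposition \ref{prop:computation}, the invariant of $u^*\alpha(\iota^*q^*\xi)$ is $(q \circ f)^*\xi|_{Y^{d-1}}$ for some $\Gamma$-map $f$. Any $\Gamma$-map $Y^{d-1} \to Y^d$ is $\Gamma$-homotopic to the inclusion. Hence this invariant is $\xi|_{Y^{d-1}}$. By Lemma \ref{lem:normal_form} (c), the class just constructed has the form $[h \circ u, \epsilon]$. Here $h \circ u$ has finite range and a uniform spectral gap, and $\epsilon$ is constant and commutes with the position. So the last claim of the theorem will follow from the injectivity.

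Suppose that $\nu(\eta_0, \eta_1) = 0$. Put $R = r^3$, $W_r = \Pat_R(S_R)$ and $h_i = \Phi_r(\eta_i)$, and take a probe $f_r$. By Lemma \ref{lem:tiling} (a) and Corollary \ref{cor:extension} (b), there is a subcomplex $W'_r \subset \Pat_{R/C^d}$ of polynomial size which receives $W_r$ and $f_r$, and in which the restriction map and $f_r \circ q$ are $\Gamma$-homotopic on the $(d-1)$-skeleton of $W_r$. We choose $r$ and $\theta$ so that the conclusions of Lemma \ref{lem:sampling} for $W'_r$, of Proposition \ref{prop:invariant} for $f_r$, and of Proposition \ref{prop:reduction} for both $\eta_i$ hold.

Let $\xi \in \K^V(W_r)$ be the pull-back of $\xi_r(\theta) \in \K^V(W'_r)$. On the $(d-1)$-skeleton, it equals $q^*\nu(\eta_0, \eta_1) = 0$. On the other hand, $\iota^*\xi$ is given by the localizers of $(h_0^\theta, h_1^\theta)$ at scale $r^2$. These stay invertible at all larger scales by Lemma \ref{lem:localizer}, so that $\iota^*\xi = \beta[h_0^\theta, h_1^\theta]$. By Proposition \ref{prop:reduction}, Theorem \ref{thm:bott} and Lemma \ref{lem:top_cell}, we conclude
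$$
[\eta_0, \eta_1] = u^*[h_0^\theta, h_1^\theta] = u^*\alpha(\iota^*\xi) = 0. \qedhere
$$
\end{proof}

\subsection{Clean phases and layers}

For the one-point subshift, $\K(\pt)$ is the Karoubi group of insulators with the exact symmetry $G$. When Bloch theory applies, it is the Freed-Moore $K$-group of the Brillouin torus in Karoubi's formulation. A class in $\Kst$ is called \textit{clean} if it comes from $\K(\pt)$, and \textit{intrinsic} otherwise. Since $\Pat_R(\pt) = V$, Proposition \ref{prop:computation} gives:

\begin{cor} \label{cor:clean}
Under $\beta$ and $\nu$, the map $\K(\pt) \to \Kst$ is the pull-back $\K^V(V) \to \K^V(Y^{d-1})$ along a $\Gamma$-map $Y^{d-1} \to V$. In particular, two clean insulators are in the same statistical phase if and only if their classes agree on $Y^{d-1}$. If $\Gamma$ is torsion-free, then every statistical phase is clean.
\end{cor}

The last claim holds because one can then take $Y^d = V$.

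To compute further, take a Clifford module $\E$ with a constant odd self-adjoint involution $\epsilon$ anti-commuting with $\gamma$. We choose it so that it contains every irreducible such module for $G_0$ infinitely often. Let $\Gr$ be the space of self-adjoint involutions $M$ which are odd for $G_0$, anti-commute with $\gamma$, and have $M - \epsilon$ compact. The group $\Gamma$ acts on $\Gr$ by $M \mapsto c(g)\rho(g)M\rho(g)^{-1}$, fixing $\epsilon$. Enlarging $\E$ does not change the weak homotopy type of $\Gr$. So Lemma \ref{lem:normal_form} (b) gives
$$
\K^V(Y^k) = [Y^k, \Gr]_\Gamma.
$$
By \cite[\S 3.2, \S 4.2]{G}, we have $\pi_p(\Gr) = T_{d-p}$, where $T_j = {}^\phi\K^{(\tau, c) + j}_{G_0}(\pt)$ is the entry of Kitaev's table in dimension $j$. Filtering by skeleta, we get:

\begin{cor} \label{cor:layers}
The group $\Kst$ has a filtration whose successive quotients are subquotients of $H^p(\Gamma; T_{d-p})$, $0 \le p \le d-1$. In particular, it is finitely generated.
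\end{cor}

The obstruction to extending a class from $Y^d$ to $Y^{d+1}$ lies in $H^{d+1}(\Gamma; T_0)$. It has to vanish for a clean phase, but Theorem \ref{thm:main} does not impose it.

\subsection{Intrinsic axion insulators}

Let $d = 3$ and $G_0 = 1$. Define $w : G \to \{ \pm 1 \}$ by $w(g) = \phi(g)c(g)\det\bar{g}$, and let $\mathbf{a} \in H^1(G; \Z_w)$ be the class of the cocycle $g \mapsto (1 - w(g))/2$. If $w$ is non-trivial, the sequence $\Z_w \to \mathbb{Q}_w \to (\mathbb{Q}/\Z)_w$ shows that $\mathbf{a}$ is the only non-zero torsion element.

\begin{cor} \label{cor:axion}
In this setting, $\Kst \cong H^1(G; \Z_w)$. The class $\mathbf{a}$ is intrinsic if $G$ contains an element $g$ with $\phi(g) = -1$ and $c(g) = 1$ of one of the following types.
\begin{itemize}
\item[(i)]
$g$ has order $2$, acts trivially on $V$, and $\rho(g)^2 = 1$.

\item[(ii)]
$g$ has order $2$, acts as a rotation by $\pi$, and $\rho(g)^2 = -1$.

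\item[(iii)]
$g$ has order $4$, acts as a rotation by $\pi/2$, and $\rho(g)^4 = 1$.
\end{itemize}
\end{cor}

\begin{proof}
The involution $\varpi = \gamma_1\gamma_2\gamma_3$ commutes with $\gamma$ and anti-commutes with every $M \in \Gr$. Thus $M$ amounts to a unitary operator between the two eigenspaces of $\varpi$, and $\Gr$ is the stable unitary group. Its groups $\pi_0$, $\pi_1$ and $\pi_2$ are $0$, $\Z$ and $0$. The winding number of a smooth loop of finite rank perturbations of $\epsilon$ is a real multiple of $i\int \mathrm{Tr}(\varpi M \, dM)$. Conjugation by $\rho(g)$ multiplies $\varpi$ by $c(g)\det\bar{g}$ and $i$ by $\phi(g)$. So $G$ acts on $\pi_1$ by $w$. By obstruction theory, $[Y^2, \Gr]_G = H^1(G; \Z_w)$, and every class extends to $Y^3$. This proves the first claim.

Let $G' = \langle g \rangle$. Since $w(g) = -1$, the class $\mathbf{a}$ restricts to the generator of $H^1(G'; \Z_w) = \Z_2$. A clean class comes from a $G$-map $V \to \Gr$, and $V$ is $G'$-contractible. It therefore suffices to see that the $G'$-fixed points of $\Gr$ are stably connected, that is, that the group $\K^V(\pt)$ formed with $G'$ vanishes.

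Put $A = \rho(g)$. In case (i), $A$ is a real structure commuting with $\gamma$ and $M$, so the group is $KO^3(\pt) = 0$. In the other cases, let $n$ be the order of $g$, and take the axis of rotation as the third axis. For a suitable sign, $A' = A\exp(\pm\frac{\pi}{n}\gamma_1\gamma_2)$ commutes with $\gamma$ and $M$, and $(A')^n = -A^n$. In case (ii), $A'$ is a real structure, and the group is again $KO^3(\pt) = 0$. In case (iii), $(A')^2$ has the eigenvalues $\pm i$, and $A'$ exchanges the two eigenspaces. So the group is $K^3(\pt) = 0$.
\end{proof}

Cases (ii) and (iii) are the symmetries $C_2T$ and $C_4T$ considered in \cite{CWBS}. We obtain insulators with these average symmetries which cannot be deformed to clean ones, even after clean insulators are added. We make no claim about the localization of the particular lattice model simulated there.


\appendix

\section{Proof of the Bott periodicity}
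\label{sec:bott}

This appendix proves Theorem \ref{thm:bott}. The proof combines Witten's deformation \cite{W} with Atiyah's rotation trick \cite{At}.

\subsection{A universal operator}

Fix $t > 0$. On $L^2(V; \Lambda)$, with the coordinate $y$, let $N$ and $F$ be given by \eqref{eq:quantization} with $\hbar = t$ and $\gamma = \gamma^\Lambda$. Evaluating $\n$ and $\chi$ at $y$, we put
\begin{align*}
B_0 &= \kappa(\n) + \chi F \chi, & K_0 &= \chi N^2 \chi, \\
B_1 &= F + N\kappa(\n)N, & K_1 &= N\chi^2N,
\end{align*}
and $B_\lambda = (1 - \lambda)B_0 + \lambda B_1$ for $\lambda \in [0, 1]$. All these operators are self-adjoint and $O(d)$-invariant. The $B_\lambda$ anti-commute with $\sigma$. The $K_j$ are compact, non-negative, and commute with $\sigma$.

\begin{lem} \label{lem:universal}
\begin{itemize}
\item[(a)]
Each $B_\lambda$ is Fredholm. The kernel of $B_1$ is spanned by an invariant unit vector $\psi_0$ of degree $0$. We write $\Pi$ for the projection onto it.

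\item[(b)]
Let $j \in \{ 0, 1 \}$, and suppose that $B_j + K_j\sigma$ is invertible. Then $(B_j, K_j)$ is joined to $(B_1, \Pi)$ by a path $(B_\lambda, K)$, with $K$ invariant, compact, non-negative and commuting with $\sigma$, along which $B_\lambda \pm K\sigma$ are invertible. For $j = 1$, the path has $\lambda = 1$ throughout.
\end{itemize}
\end{lem}

\begin{proof}
A multiplication operator and a Fourier multiplier have a compact commutator if both functions are bounded and continuous, with oscillation on unit balls tending to zero at infinity \cite{Co}. Thus, modulo compact operators,
$$
B_\lambda^2 \equiv (1 - \lambda + \lambda N^2)^2 \lvert \n \rvert^2 + (\lambda + (1 - \lambda)\chi^2)^2(1 - N^4),
$$
and the factors commute. Since $(1 - \lvert \n \rvert^2)N$ is compact, we have $\lvert \n \rvert = 1$ or $N = 0$ at each point of the joint essential spectrum. In both cases the right hand side is positive. So $B_\lambda$ is Fredholm.

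We have $B_1 = NDN$, where $D = t\sum_j \gamma^\Lambda_j\partial_j + \kappa(\nabla f)$ and $f = (1 + \lvert y \rvert^2)^{1/2}$. With $a_j = t\partial_j + \partial_jf$, we get $D = \sum_j (e_ja_j + e_j^*a_j^*)$ and
$$
D^2 = \sum_j a_j^*a_j + 2t\sum_{i, j} (\partial_i\partial_jf) \, e_ie_j^*.
$$
As the Hessian of $f$ is positive definite, $\Ker D$ is spanned by $e^{-f/t}$. Hence $\Ker B_1$ is spanned by $N^{-1}e^{-f/t}$. This proves (a).

If $(B_\lambda \pm K\sigma)\psi = 0$, the real part of the inner product with $\sigma\psi$ gives $\langle \psi, K\psi \rangle = 0$. So $B_\lambda \pm K\sigma$ is invertible if and only if $\Ker B_\lambda \cap \Ker K = 0$. For (b), we first add to $K_j$ a growing multiple of an injective invariant non-negative compact operator on $L^2(V)$. We next move $\lambda$ to $1$, and finally move $K$ linearly to $\Pi$.
\end{proof}

\subsection{The two compositions}

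\begin{proof}[Proof that $\alpha\beta$ is the identity]
Let $(\eta_0, \eta_1)$ be a pair of involutions on a finite crystal $H$. For large $\ell$, their localizers and the inverses of these are uniformly bounded, and the localizers are $O(1/\ell)$-Lipschitz in $x$. Hence $\alpha$ can be computed with $\hbar = t\ell$ for a small fixed $t$. The resulting operators act on $L^2(V; H \otimes \Lambda)$, and have uniformly bounded inverses.

On the summand at $z \in \Lat$, we use the coordinate $y = (x - z)/\ell$. This identifies the space with $H \otimes L^2(V; \Lambda)$, and the operators with
$$
1 \otimes B_1 + N\chi\eta_i^\ell\chi N\sigma.
$$
Here $\eta_i^\ell$ is obtained from $\eta_i$ by tensoring the entry at $(z, z')$ with the translation of $y$ by $(z - z')/\ell$. Since $\chi N$ is compact and $\eta_i$ is a limit of operators of finite range, the second term approaches $\eta_i \otimes K_1\sigma$ in norm as $\ell \to \infty$. Thus our pair is equivalent to the pair $1 \otimes B_1 + \eta_i \otimes K_1\sigma$, whose members are invertible.

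On the eigenspaces of $\eta_i$, these operators are $B_1 \pm K_1\sigma$. By Lemma \ref{lem:universal} (b), we can deform $K_1$ to $\Pi$. The terms $\eta_i \otimes K\sigma$ are locally compact for the position $x = z + \ell y$, so this is a path of pairs. Lemma \ref{lem:normal_form} (a), applied to $J\psi = \psi \otimes \psi_0$, now gives back $(\eta_0, \eta_1)$.
\end{proof}

\begin{proof}[Proof that $\beta\alpha$ is the identity]
Let $(M_0, M_1)$ be a Clifford pair of involutions on $\E$, and define $h_i$ by \eqref{eq:quantization}. The commutators of $h_i$ in \eqref{eq:square} are uniformly small when $\hbar/\ell$ is small. So $\beta$ can be computed with $\ell = \hbar/t$ for a small fixed $t$, and the inverses of the localizers are bounded uniformly as $\hbar \to 0$.

At $x \in V$, we use the coordinate $y = (x - X)/\ell$ on $L^2(V; \E \otimes \Lambda)$, and put $g_j = \gamma_j\sigma$, where $\gamma$ is the Clifford action on $\E$. Since $M_i$ is uniformly continuous and $N\chi$ is compact on $L^2(V)$, the localizer is
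$$
\kappa(\n) - \chi \Big( t\sum_j g_j\partial_jN^2 \Big) \chi + K_0M_i(s, x)\sigma + o(1)
$$
as $\hbar \to 0$, uniformly in $(s, x)$. We may drop the error.

The operators $g_j$ and $\gamma^\Lambda_j$ are skew-adjoint, have square $-1$, and anti-commute with each other, with $\kappa$ and with $M_i\sigma$. The even unitary $U = \exp(\frac{\pi}{4}\sum_j \gamma^\Lambda_jg_j)$ commutes with $\kappa$ and $M_i\sigma$, and satisfies $Ug_jU^* = -\gamma^\Lambda_j$ and $U\gamma^\Lambda_jU^* = g_j$. Conjugation by $U$ turns our Clifford pair into
$$
B_0 + K_0M_i(s, x)\sigma, \qquad \mbox{with the Clifford action $g_j$.}
$$
By Lemma \ref{lem:universal} (b), we can deform $(B_0, K_0)$ to $(B_1, \Pi)$. The translates of $B_\lambda$ and of compact operators are norm-continuous in $x$, so this is a path of Clifford pairs in the original coordinates. Finally, let $J(x)$ tensor a vector in $\E$ with the translate of $\psi_0$ centered at $x$. It intertwines $\gamma_j$ with $g_j$ and $M_i$ with $B_1 + \Pi M_i\sigma$. Lemma \ref{lem:normal_form} (a) gives back $(M_0, M_1)$.
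\end{proof}


\section{Size of clusters}
\label{sec:percolation}

This appendix supplies the percolation estimate used in \S\ref{sec:defects}. The argument is that of Gou\'er\'e \cite{Gou}.

\begin{lem} \label{lem:percolation}
Let constants $C_k$, $k \ge 1$, be given. Let $R_0$ be large in terms of them, and put $R_n = 2^nR_0$. Suppose that, for $y \in \Lat$ and $n \ge 0$, the ball $B(y, R_n)$ is selected according to the variables within distance $R_n$ of $y$, with probability at most $C_kR_n^{-k}$ for every $k$. Then the following holds for $x \in V$, except on an event of probability $O(L^{-\infty})$, uniformly in $x$ and the selection rules. No selected ball of radius greater than $L$ meets the closure of $B(x, 2L)$, and the component of $x$ in the union of the selected balls lies in $B(x, 2L)$.
\end{lem}

\begin{proof}
By a union bound, a selected ball of radius greater than $L$ meets the closure of $B(x, 200L)$ with probability at most $\varepsilon(L)$, where $\varepsilon(L) \le C'_k\max(L, R_0)^{-k}$ for every $k$.

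Let $E(x, L)$ be the event that the selected balls of radius at most $L$ contain a path from $B(x, L)$ to the complement of $B(x, 2L)$. It depends on the variables within distance $4L$ of $x$. Let $\pi(L)$ be the supremum of its probability over $x$ and all selection rules as in the statement. Then $\pi(L) = 0$ for $L < R_0$.

We cover the spheres of radii $120L$ and $180L$ about $x$ by boundedly many balls of radius $L$ centered on them. Suppose that $E(x, 100L)$ occurs, and that no selected ball of radius greater than $L$ meets the closure of $B(x, 200L)$. Then $E(x', L)$ and $E(x'', L)$ occur for some centers $x'$ and $x''$ on the two spheres. These events are independent, so that
$$
\pi(100L) \le C\pi(L)^2 + \varepsilon(L).
$$
Let $\pi_j$ and $\varepsilon_j$ be the suprema of $\pi$ and $\varepsilon$ over $100^{j-1}R_0 \le L < 100^jR_0$. We have $\pi_0 = 0$, and $4C\varepsilon_j \le 1$ for large $R_0$. By induction, $C\pi_j \le 1/2$. Hence $\pi_{j+1} \le \pi_j/2 + \varepsilon_j$, and $\pi_j \to 0$. For each $k$, we therefore have $\pi_{j+1} \le 100^{-k}\pi_j + \varepsilon_j$ for large $j$. This implies $\pi(L) = O(L^{-\infty})$. The exceptional event in the lemma has probability at most $\pi(L) + \varepsilon(L)$.
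\end{proof}


\end{document}
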